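# The scaling limit of the trace of a one-dimensional stable random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a symmetric random walk on $\mathbb Z$ whose step probabilities decay like $|x|^{-1-\alpha}$, with $\alpha\in(1/2,1)$. In this range the limiting stable process is transient and has double points. We prove that the graph distance and the effective resistance on the trace of the walk have scaling limits. The limits are measurable functions of the stable process and do not depend on the step distribution, and the normalizing constants are regularly varying. Consequently, the trace converges in the Gromov–Hausdorff–Prokhorov sense and random walk on the trace converges to a diffusion. The main step is to show, by resampling isolated pieces of the path, that any two members of a family of weighted distances are asymptotically proportional.

## 1 Introduction

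### 1.1 Overview

The *trace* of a random walk is the graph formed by the sites it visits and the edges it traverses. Its graph distance and effective resistance were studied by Burdzy and Lawler [BL90]. The basic problem is to show that these two metrics have scaling limits.

If the limiting process is injective, then the trace has no macroscopic cycles. This is the case for simple random walk in dimension $d\ge4$, where the limit is a half-line [Cro09, CS23]. If the limiting process is transient and has double points, then the trace has cycles at every scale. The distance exponents are unknown, and there is no explicit candidate for the limit.

Two recent works concern this second regime. Bäumler and Hutchcroft [BH26] study self-similar random quotients of the line, a class which includes the traces of Brownian motion and of stable processes. They discretize time and prove that the expected graph distance has a growth exponent, as does the expected resistance under a condition on the degrees. Shiraishi [Shi26] obtains the distance exponent and subsequential limits for the same discretization of three-dimensional Brownian motion. Neither paper proves convergence of the metric or treats the trace of a lattice walk.

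We solve the scaling limit problem for symmetric stable walks on $\mathbb Z$ throughout this regime, which corresponds to $\alpha\in(1/2,1)$. We construct both limiting metrics from the stable process and prove that the discrete metrics converge to them.

Uniqueness of the scaling limit is known for some other random metrics with unknown exponents. These include Liouville quantum gravity [GM21, DG23], critical long-range percolation [DFH23], and critical planar percolation [ĐMMY26]. We use the strategy of [GM21, DG23], in which an optimizer for one metric is forced through regions where a second metric is comparatively small. As in [DG23, Section 4], we do this by counting modified configurations. Local modifications of this kind go back to [BK93]. Our modification replaces one isolated piece of the walk by another, and it treats shortest paths and electrical currents together.

### 1.2 Main results

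Fix $\alpha\in(1/2,1)$. Let $S$ be a random walk on $\mathbb Z$ started from $0$ whose step distribution $p$ satisfies

$$p(0)=0,\qquad p(x)=p(-x)>0\ \text{ for }x\ne0,\qquad \lim_{|x|\to\infty}|x|^{1+\alpha}p(x)\in(0,\infty).\tag{1.1}$$

For real $N\ge1$, let $T_N=\min\{n:|S_{n+1}|>N\}$ and let $\mathcal G_N$ be the trace of $S_0,\dots,S_{T_N}$, viewed as a simple graph. An index $q\in\{1,2\}$ distinguishes the graph distance ($q=1$) from the effective resistance ($q=2$). For $u,v\in[0,1]$, let $R_{q,N}(u,v)$ be the corresponding distance in $\mathcal G_N$ between $S_{\lfloor uT_N\rfloor}$ and $S_{\lfloor vT_N\rfloor}$. Put $\mathfrak a_q(N)=\mathbb E[R_{q,N}(0,1)]$.

Let $X$ be a symmetric $\alpha$-stable process and let $\zeta$ be its exit time from $[-1,1]$. Set $\widehat X_u=X_{u\zeta}$ for $u\in[0,1)$ and $\widehat X_1=X_{\zeta-}$.

**Definition 1.1.** For $\varepsilon>0$, cut $[0,1]$ into *pieces* at the jumps of $\widehat X$ of size at least $\varepsilon$. Join consecutive pieces by a unit edge, and identify two pieces whenever the closures of their ranges intersect. Let $D_q^\varepsilon(u,v)$ be the graph distance ($q=1$) or effective resistance ($q=2$) in this finite network between the pieces containing $u$ and $v$.

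**Theorem 1.2.** *For $q\in\{1,2\}$ there is a deterministic $\theta_q\in(0,\alpha]$ such that, as $\varepsilon\to0$, the functions $\varepsilon^{\theta_q}D_q^\varepsilon$ converge in probability, uniformly on $[0,1]^2$. The limit $D_q$ is a continuous pseudometric, and a.s. $D_q(0,1)>0$.*

**Theorem 1.3.** *For every $p$ satisfying (1.1), the function $\mathfrak a_q$ is regularly varying with index $\theta_q$. Moreover, as $N\to\infty$,*

$$\left(\frac{S_{\lfloor\,\cdot\,T_N\rfloor}}N,\ \frac{R_{1,N}}{\mathfrak a_1(N)},\ \frac{R_{2,N}}{\mathfrak a_2(N)}\right)\longrightarrow\left(\widehat X,\ \frac{D_1}{\mathbb E[D_1(0,1)]},\ \frac{D_2}{\mathbb E[D_2(0,1)]}\right)$$

*in law, for the Skorokhod topology in the first coordinate and the uniform topology in the other two.*

Let $\mathcal M_q$ be the quotient of $[0,1]$ by $\{D_q=0\}$. We equip it with the metric $D_q/\mathbb E[D_q(0,1)]$ and the image of Lebesgue measure, and root it at $0$. Let $e_N$ be the number of edges of $\mathcal G_N$.

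**Corollary 1.4.** *Equip $\mathcal G_N$ with its $q$-th metric divided by $\mathfrak a_q(N)$ and its normalized degree measure. Then $\mathcal G_N$ converges in law to $\mathcal M_q$ in the rooted Gromov–Hausdorff–Prokhorov topology. Jointly with this convergence for $q=2$, the unit-rate simple random walk on $\mathcal G_N$ started from $0$ and sped up by $2e_N\mathfrak a_2(N)$ converges in law to the process associated with the measured resistance space $\mathcal M_2$.*

We do not compute $\theta_q$. We also do not treat dimensions two and three. Our proof uses that a gap in the range separates the line (Step 1 in Section 3.4).

### 1.3 Outline

For $\rho\ge1$, give weight $1$ to the edges of length at least $\rho$ and weight $0$ to the others. The choice $\rho=1$ gives the original metrics, and the choice $\rho=\varepsilon N$ gives a discrete version of $D_q^\varepsilon$. The main estimate, Proposition 4.5, says that the metrics for two cutoffs are nearly proportional whenever both cutoffs are much smaller than $N$.

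**Section 2** shows that each weighted distance has a typical size which grows polynomially.

**Section 3** organizes the range into nested clusters. Apart from a negligible set, every point belongs to many *nice* clusters. A flow can enter a nice cluster only through *islands*, which are pieces of the path at a distance from the rest of the path.

**Section 4** contains the core argument. Suppose that the ratio of the two metrics across an island is at most $\lambda$ with positive probability, at many scales. By resampling islands, we show that almost all the energy of an optimal flow lies in isolated pieces where the ratio is at most about $\lambda$. This bounds the macroscopic ratio. A minimax choice of $\lambda$ then gives matching bounds in the two directions.

**Section 5** proves convergence for $\rho=\varepsilon N$ with $\varepsilon$ fixed and deduces the main results.

## 2 Preliminaries

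### 2.1 Notational conventions

We fix $q$ and drop it from the notation. We write $B_r(x)=[x-r,x+r]$. A *path* is a finite sequence $\omega=(\omega_0,\dots,\omega_T)$ of integers, and its weight is $W(\omega)=\prod_tp(\omega_t-\omega_{t-1})$. Its trace is $G(\omega)$, and $\omega[s,t]$ denotes a subpath or its vertex set.

Constants $c,C>0$ depend on $p$ and on parameters which have already been fixed. They never depend on radii, on the cutoffs $\rho,\widetilde\rho$, or on the numbers $K$ and $\lambda$ introduced below. We write $\asymp$ for two-sided bounds with such constants.

### 2.2 Estimates for the walk

By [BaL02], we have $\mathbb P[S_n=0]\le Cn^{-1/\alpha}$, and the Green's function satisfies $g(x)\asymp(1+|x|)^{\alpha-1}$. Comparing expected occupation times gives, for $r\ge1$,

$$\mathbb P_x[S\text{ hits }B_r(z)]\asymp\left(1\wedge\frac r{|x-z|}\right)^{1-\alpha}.\tag{2.1}$$

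Let $\tau_r$ be the exit time of $B_r(0)$. We have $\mathbb E[|S_1|\wedge r]\le Cr^{1-\alpha}$ and $\mathbb P[|S_1|>2r]\ge cr^{-\alpha}$. Hence

$$\mathbb P[\tau_r\le n]\le Cn/r^\alpha,\qquad\mathbb P[\tau_r>n]\le Ce^{-cn/r^\alpha},\qquad Z_r:=\mathbb E[\tau_r]\asymp r^\alpha.\tag{2.2}$$

Decomposing according to the last step gives

$$\mathbb P[S_{\tau_r}=y]\asymp r^\alpha|y|^{-1-\alpha},\qquad|y|\ge2r.\tag{2.3}$$

Let $\Omega_r$ be the set of paths of any duration which start at $0$ and stay in $B_r(0)$. Its total weight is $Z_r$, so $\nu_r=W/Z_r$ is a probability measure on $\Omega_r$. For $r'\ge r$,

$$\nu_{r'}\ge c(r/r')^\alpha\nu_r.\tag{2.4}$$

Since $\nu_r[F]=Z_r^{-1}\mathbb E\sum_{T<\tau_r}F(S[0,T])$, the Cauchy–Schwarz inequality gives

$$\nu_r[\mathcal B]\le C\,\mathbb P\big[S[0,T]\in\mathcal B\text{ for some }T<\tau_r\big]^{1/2}.\tag{2.5}$$

Fix a large constant $M_0$. For $\pi\in\Omega_r$, a path *makes an $r$-detour along $\pi$* if it does the following. It first leaves $B_{2r}(0)$ at a point $y\in[20r,21r]$, follows $y+\pi$, steps into $[M_0r,2M_0r]$, and afterwards avoids $B_{400r}(0)$.

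**Lemma 2.1.** *Let $r\ge1$ and $\mathcal A\subset\Omega_r$. The probability of an $r$-detour along an element of $\mathcal A$ is at least $c\nu_r[\mathcal A]$. This holds for $S$ started anywhere in $B_r(0)$, and under $\nu_N$ for $N\ge4M_0r$.*

*Proof.* By (2.2), the first requirement has probability at least $c$. Following $y+\pi$ and making the next step has probability at least $cW(\pi)r^{-\alpha}\ge c\nu_r[\pi]$. By (2.1), the last requirement has probability at least $3/4$ if $M_0$ is large. With probability at least $3/4$ the walk also stays in $B_N(0)$ for $\lfloor cN^\alpha\rfloor$ further steps, which gives the assertion for $\nu_N$. ∎

### 2.3 Weighted distances

Fix $\rho\ge1$ and give the edge $e=\{x,y\}$ the weight $w(e)=\mathbf 1\{|x-y|\ge\rho\}$. For a graph $G$ on a subset of $\mathbb Z$, let

$$R_G(x,y)=\min\Big\{\sum_ew(e)|f(e)|^q:\ f\text{ is a unit flow from }x\text{ to }y\text{ in }G\Big\}.$$

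This is the graph distance or effective resistance after contracting the edges of weight zero. It is a pseudometric and it decreases when edges are added. We always choose minimizing flows to be acyclic, so that $|f|\le1$. For a path $\omega$, put

$$\ell(\omega)=R_{G(\omega)}(\omega_0,\omega_T),\qquad\Gamma(\omega)=\max_{t\le T}\ell(\omega[0,t]).$$

Both quantities are subadditive under concatenation and are at most the number of steps of length at least $\rho$. Also $R_{G(\omega)}\le2\Gamma(\omega)$. The typical size of distances at radius $r$ is

$$a(r):=1+\nu_r[\ell].$$

**Lemma 2.2.** *There is $\beta>0$ such that for $r'\ge r\ge\rho$ and $t>0$,*

$$c(r'/r)^\beta\le a(r')/a(r)\le C(r'/r)^\alpha,\tag{2.6}$$

$$\mathbb P\big[\Gamma(S[0,\tau_r\vee\lceil r^\alpha\rceil])>ta(r)\big]\le Ce^{-ct}.\tag{2.7}$$

*Moreover, $\nu_r[\ell\ge ca(r)]\ge c$ for $r\ge C\rho$.*

Steps 2 and 3 below adapt arguments from [BH26, Section 2] and [Shi26, Section 2].

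*Proof. Step 1: polynomial growth.* If a path makes an $r$-detour along $\pi$, then $y+\pi$ is attached to the past and to the future by two bridges. For $r\ge\rho$, the first bridge and $y+\pi$ contribute at least $1+\ell(\pi)$ to $\ell$. These sets of edges are disjoint for different radii of the form $r=4^{-j}N$. By Lemma 2.1, and by (2.4) for the boundedly many remaining terms,

$$a(N)\ge c\,\Sigma(N),\qquad\text{where}\quad\Sigma(N):=\sum_{j\ge0:\ 4^{-j}N\ge\rho}a(4^{-j}N).$$

Thus $\Sigma(N/4)\le(1-c)\Sigma(N)$. Together with (2.4), this proves the lower bound in (2.6).

*Step 2: tails.* Let $n_r=\lceil r^\alpha\rceil$ and $\gamma(r)=1+\mathbb E[\Gamma(S[0,n_r])]$. Cut the walk successively whenever $\ell$ of the current segment exceeds $2\gamma(r)$. Each segment has $\Gamma\le3\gamma(r)$. The segments are independent, and each is completed within $n_r$ steps with probability at most $1/2$. Hence $\Gamma(S[0,n_r])/\gamma(r)$ has an exponential tail. By subadditivity and (2.2), the bound (2.7) holds with $\gamma$ in place of $a$. In particular $a\le C\gamma$. Subadditivity also gives $\gamma(r')\le C(r'/r)^\alpha\gamma(r)$.

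*Step 3: comparison of $\gamma$ and $a$.* Choose $M$ so that $\mathbb E[\Gamma(S[0,n_r]);\tau_{Mr}\le n_r]\le\gamma(r)/2$. Let $L\ge2$ and $r\ge L\rho$. Cut $[0,n_r]$ along a uniformly shifted grid of mesh $n_{r/L}$. Then $\Gamma(S[0,n_r])$ is at most the sum of $\ell(S[0,t])$ over the grid times, plus the largest value of $\Gamma$ on a block. Taking expectations on $\{\tau_{Mr}>n_r\}$ gives

$$\gamma(r)\le CL^\alpha a(Mr)+C(\log L)\gamma(r/L),$$

with $C$ independent of $L$. By Step 1, $a(Mr/L)\le CL^{-\beta}a(Mr)$. Fix $L$ large and iterate, using that $\gamma$ is bounded on $[\rho,L\rho]$. We obtain $\gamma(r)\le Ca(Mr)$. Hence $a\asymp\gamma$ on $[\rho,\infty)$, which completes the proofs of (2.6) and (2.7). The last assertion follows from the Paley–Zygmund inequality. ∎

Apply (2.7) to consecutive blocks of $\lceil(\delta N)^\alpha\rceil$ steps. For $\rho/N\le\delta\le1/2$, this gives

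$$\mathbb E\Big[\max_{\substack{s,t\le T<\tau_N\\|s-t|\le(\delta N)^\alpha}}R_{G(S[0,T])}(S_s,S_t)\Big]\le C\delta^\beta\log(1/\delta)\,a(N).\tag{2.8}$$

**Lemma 2.3.** *For each $\varepsilon>0$ there is $\eta>0$ such that the following holds for $r\ge\rho/\eta$. With probability at least $1-\varepsilon$, there are $r'\in[\eta r,r]$ and $t\ge0$ such that*

$$S[0,t]\subset B_{r'}(0),\qquad|S_u|>10r'\ \text{ for all }u>t,\qquad\ell(S[0,t])\ge\eta a(r).$$

*Moreover,*

$$\nu_r\big[\eta a(r)\le\ell\le a(r)/\eta\big]\ge1-\varepsilon.\tag{2.9}$$

*Proof.* Let $s_j=\Lambda^{2(j-n-1)}r$ for $1\le j\le n$, where $\Lambda>2M_0$. By (2.1) and (2.3), the following holds outside an event of probability $Cn\Lambda^{-c}$. For each $j$, the walk is in $B_{s_j}(0)$ at time $\tau_{s_j/\Lambda}$ and avoids $B_{400s_j}(0)$ after time $\tau_{\Lambda s_j}$.

Suppose that the walk is in $B_{s_j}(0)$ at the first of these two times. By Lemmas 2.1 and 2.2, it has conditional probability at least $c$ to make an $s_j$-detour with $\ell(\pi)\ge ca(s_j)$ between the two times. One such success gives the first assertion, with $r'=32s_j$ and $t$ the last time of $y+\pi$. The failure probability is at most $(1-c)^n+Cn\Lambda^{-c}$. Choose $n$ and then $\Lambda$ large.

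On the event just constructed, $\ell(S[0,T])\ge\ell(S[0,t])$ for every $T\ge t$. Apply this with $\delta r$ in place of $r$, and note that $\nu_r[\Omega_{\delta r}]\le C\delta^\alpha$. By (2.5) we obtain the lower bound in (2.9), after decreasing $\eta$. The upper bound follows from (2.7). ∎

## 3 Nice clusters

### 3.1 Definitions and statement

In Sections 3 and 4 we fix two cutoffs $\rho,\widetilde\rho\ge1$ and put $\rho_*=\rho\vee\widetilde\rho$. A tilde indicates that an object is defined using $\widetilde\rho$. We write $r_k=2^{-k}N$ and call $k$ a *level*.

A *$k$-cluster* of a path $\omega$ is a class of the equivalence relation on its vertices generated by $|x-y|\le r_k$. Any two clusters are nested or disjoint. For a cluster $V$, let $\partial V$ be the set of edges of $G(\omega)$ with exactly one endpoint in $V$, and let $G[V]$ be the induced subgraph. Let $U(V)$ be the largest $R_{G[V]}$-distance between two vertices in the same component of $G[V]$.

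A time interval $J\subset[1,T-1]$ is an *island of size $r$* if the sites visited during $J$ have diameter at most $r$ and are at distance more than $4r$ from the sites visited at other times. An island is attached to the rest of the trace only by its entry and exit edges. We write $\ell(J)$ for $\ell$ of the corresponding subpath.

**Definition 3.1.** A $k$-cluster $V$ is *nice*, with constant $A$, if the following hold.

1. $\#\partial V\le A$.
2. $U(V)\le Aa(r_k)$ and $\widetilde U(V)\le A\widetilde a(r_k)$.
3. Either $V$ contains $\omega_0$ or $\omega_T$, or each edge of $\partial V$ is the entry or exit edge of an island $J$ with vertices in $V$ and size in $[r_k/A,r_k]$ such that
$$a(r_k)/A\le\ell(J),\qquad\widetilde\ell(J)\le A\widetilde a(r_k).$$

**Proposition 3.2.** *There are $A>1$ and $c_1\in(0,1)$ with the following property. Let $K\ge A$ and $r_K\ge A\rho_*$. Call a $K$-cluster* exceptional *if it is contained in a nice $k$-cluster for fewer than $c_1K$ levels $k\in[1,K]$. With $\nu_N$-probability at least $1-C2^{-cK}$,*

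$$\sum_{V\text{ exceptional}}(\#\partial V+2)^2\,(\widetilde U(V)+1)\le2^{\beta K/2}\,\widetilde a(r_K).\tag{3.1}$$

To prove this, we cut the walk into pieces whose size is proportional to their distance from a given point. There are only $O(K)$ such pieces, so rare events affect few levels.

### 3.2 Trials

A *center* is one of the $O(2^K)$ points $z\in r_K\mathbb Z\cap B_N(0)$. Fix a center $z$ and a parameter $b\ge8$, and suppose $r_K\ge b\rho_*$. Put $|x|_z=|x-z|\vee r_K$. Let $\sigma_0=0$, $Y_n=S_{\sigma_n}$ and $d_n=|Y_n|_z$, where $\sigma_{n+1}$ is the first exit time of $B_{d_n/b}(Y_n)$ after $\sigma_n$.

The $n$-th *trial* consists of its *body* $S[\sigma_n,\sigma_{n+1}-1]$ and its *final step*. Let $\mathcal F_n$ be the past at time $\sigma_n$ and let $\Delta_n=|\log_2(d_{n+1}/d_n)|$. By (2.3), for $j\ge2$,

$$\mathbb P[d_{n+1}\ge2^jd_n\mid\mathcal F_n]\le C2^{-\alpha j},\qquad\mathbb P[d_{n+1}\le2^{-j}d_n\mid\mathcal F_n]\le C2^{-j}.\tag{3.2}$$

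**Lemma 3.3.** *There is $C_1$, independent of $b$, such that $n_*:=\lceil C_1b^\alpha K\rceil$ satisfies $\mathbb P[\sigma_{n_*}<\tau_N]\le C2^{-2K}$.*

*Proof.* The function $u(x)=\mathbb P_x[S\text{ hits }B_{r_K}(z)]$ is superharmonic. Hence $\xi=u(Y_{n+1})/u(Y_n)$ has conditional mean at most $1$. By (2.1) and (2.3), we have $\xi\le1/4$ with conditional probability at least $cb^{-\alpha}$. Since $2\sqrt\xi=1+\xi-(1-\sqrt\xi)^2$, it follows that $\mathbb E[u(Y_n)^{1/2}]\le(1-cb^{-\alpha})^n$. Finally, $u\ge c2^{-K}$ on $B_N(0)$. ∎

### 3.3 Long steps lead to isolated pieces

**Lemma 3.4.** *Given $\varepsilon>0$ and $Q\ge2$, there are $M,\kappa,\eta>0$ such that the following holds with probability at least $1-C2^{-K}$, provided $K$ and $r_K/\rho_*$ are large. For every vertex $v$ of $S[0,T_N]$, all but $\varepsilon K$ levels $k\in[1,K]$ have the properties below. Here $\mathcal S=\{y:r_k/Q\le|y-v|\le Qr_k\}$, and a step $(S_{u-1},S_u)$ is called* long *if $u\le T_N$ and its length exceeds $r_k$.*

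1. *At most $M$ long steps have an endpoint in $\mathcal S$.*
2. *If a long step has $S_{u-1}\in\mathcal S$, then $S[u,T_N]$ avoids $B_{\kappa r_k}(S_{u-1})$.*
3. *If a long step has $S_u\in\mathcal S$, then there are $r'\in[\eta r_k,\kappa r_k/10]$ and $t\ge u$ such that $S[u,t]\subset B_{r'}(S_u)$, the path $S[t+1,T_N]$ avoids $B_{10r'}(S_u)$, and*
$$\ell(S[u,t])\ge\eta a(r_k),\qquad\widetilde\ell(S[u,t])\le\widetilde a(r_k)/\eta.$$

*Proof.* By a union bound, it suffices to treat the vertices $v\in B_{r_K/2}(z)$ for one center $z$, with error probability $C2^{-2K}$. Use trials with $b=16Q$. We may assume that $\sigma_{n_*}\ge\tau_N$.

*Step 1: bad trials.* Call the first and last point of each body a *station*. A station is *tracked* if it is among the first $M'$ stations in its dyadic shell $\{2^i\le|y|_z<2^{i+1}\}$. Let $\mathcal Y_n$ consist of the tracked stations $y$ which have appeared by time $\sigma_n$ and satisfy $|\log_2(|y|_z/d_n)|\le\Lambda+1$. Then $\#\mathcal Y_n\le CM'\Lambda$. For a small $\delta\le2^{-\Lambda}$, call trial $n$ *bad* if one of the following occurs.

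- (a) $\Delta_n>\Lambda$.
- (b) $|Y_{n+1}-y|\le\delta d_n$ for some $y\in\mathcal Y_n$.
- (c) The body comes within $2\delta^3d_n$ of some $y\in\mathcal Y_n$ with $|Y_n-y|\ge\delta^2d_n$.
- (d) The trial has no initial segment as in Lemma 2.3, centered at $Y_n$ with $r=\delta^4d_n$ and constant $\eta'$, which also has $\widetilde\ell\le\widetilde a(r)/\eta'$. Here the no-return condition is imposed only until $\sigma_{n+1}$.

In case (b), the point $y$ is at distance at least $d_n/(2b)$ from $Y_n$. So (2.1) bounds the conditional probabilities of (b) and (c) by $CM'\Lambda\delta^{1-\alpha}$. We use (3.2) for (a), and Lemma 2.3 and (2.7) for (d). Given $M'$, choosing $\Lambda$, $\delta$ and $\eta'$ in this order makes the conditional probability of a bad trial as small as we wish.

Call a level $k$ *spoiled* if $r_k<Qr_K$, or if the set $\{r_k/(4Q)\le|y|_z\le4Qr_k\}$ contains one of the following points coming from the first $n_*$ trials: an untracked station, or $Y_n$ or $Y_{n+1}$ for a bad trial $n$. At most $2n_*/M'$ shells contain untracked stations. Each such shell and each bad trial spoils at most $C\log Q$ levels. Choose $M'$ large and then the other parameters as above. A binomial tail bound shows that at most $\varepsilon K$ levels are spoiled, outside an event of probability $2^{-2K}$.

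*Step 2: unspoiled levels.* Let $k$ be unspoiled and let $y\in\mathcal S$ be an endpoint of a long step. Then $|y|_z\in[r_k/(2Q),2Qr_k]$, so any body containing $y$ has diameter at most $r_k/2$. The step is therefore the final step of a trial, say of trial $n-1$, and $y$ is a tracked station. This proves assertion 1.

We claim that the body of each trial $n'\in[n,n_*)$ avoids $B_{\delta^3|y|_z}(y)$. Suppose not. Then $|y|_z/d_{n'}\in[1/2,2]$, so neither trial $n'$ nor trial $n'-1$ is bad. By (c), $|Y_{n'}-y|<\delta^2d_{n'}$. If $n'>n$, this contradicts (a) or (b) for trial $n'-1$. If $n'=n$ and $y$ is the starting point of the step, it contradicts $|Y_n-y|>r_k$. Thus the claim holds, with the sole exception of $n'=n$ when $y=Y_n$.

This gives assertion 2 with $\kappa=\delta^3/(2Q)$. In the exceptional case trial $n$ is not bad, so (d) and (2.6) give assertion 3. ∎

### 3.4 Proof of Proposition 3.2

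Let $\varepsilon=\beta/100$. By (2.5), we may work with $S$ and prove statements simultaneously for all $\omega=S[0,T]$ with $T<\tau_N$. Fix a center $z$ and use trials with $b=8Q$, where $Q$ is chosen below. We may assume that $\sigma_{n_*}\ge\tau_N$ for every center. If $\omega$ has a vertex $v\in B_{r_K/2}(z)$, write $V_k$ for its $k$-cluster.

A body which meets $B_{Qr_k}(z)$ has $d_n\le2Qr_k$. It therefore has diameter at most $r_k/2$ and lies in a single $k$-cluster.

*Step 1: clusters have bounded diameter.* Suppose that $V_k\not\subset B_{Qr_k}(z)$. Then $V_k$ leaves no gap longer than $r_k$ in one of the two intervals forming $\{Qr_k/2\le|x-z|\le Qr_k\}$. This requires at least $Q/8$ trials with $d_n\in[Qr_k/4,2Qr_k]$. A trial satisfies this condition for at most four levels. So there are at most $32n_*/Q$ such levels. Since $\alpha<1$, this is at most $\varepsilon K$ for large $Q$.

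*Step 2: internal distances.* Let $\Gamma_n$ be the value of $\Gamma$ on the $n$-th body. By (2.7), outside an event of probability $C2^{-2K}$,

$$\sum_{n<n_*}\frac{\Gamma_n+1}{a(d_n/b)}+\sum_{n<n_*}\frac{\widetilde\Gamma_n+1}{\widetilde a(d_n/b)}\le CK.\tag{3.3}$$

Assume this for every center. If $V_k\subset B_{Qr_k}(z)$, then $G[V_k]$ is a union of bodies and final steps, so

$$U(V_k)\le\sum_{n<n_*:\ d_n\le2Qr_k}(2\Gamma_n+1).$$

Divide by $a(r_k)$ and sum over these $k$. By (2.6) and (3.3), the result is at most $CK$. The same holds for $\widetilde U$. For large $A$, condition 2 of Definition 3.1 therefore fails for at most $\varepsilon K$ of these levels.

*Step 3: skipped levels.* Call $k\le K-L$ *skipped* if a step of length more than $r_k$ has an endpoint in $B_{2^{-L}r_k}(z)$. Such a step is the final step of a trial $n$ with

$$2^{L-1}(d_n\wedge d_{n+1})\le r_k\le4(d_n\vee d_{n+1}).$$

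For $L\ge4$, the number of skipped levels is thus at most $\sum_{n<n_*}\Delta_n'$, where $\Delta_n'=\Delta_n\mathbf 1\{\Delta_n\ge L-2\}$.

Let $h_n=\mathbb P[S\text{ hits }B_{r_K}(z)\mid\mathcal F_n]$, which is a martingale. By (2.1), $h_{n+1}\le Ch_n$ if $d_{n+1}\ge d_n$, and $h_{n+1}\le C2^{(1-\alpha)\Delta_n}h_n$ otherwise. So (3.2) gives

$$\mathbb E\big[h_{n+1}2^{(\alpha-\varepsilon)\Delta_n'}\mid\mathcal F_n\big]\le(1+C2^{-\varepsilon L})h_n.$$

Choose $L$ so that $(1+C2^{-\varepsilon L})^{n_*}\le2^{\varepsilon K}$. Call $z$ *bad* if $S[0,\sigma_{n_*}]$ hits $B_{r_K}(z)$ and $\sum_{n<n_*}\Delta_n'\ge(1-10\varepsilon)K$. Then

$$\mathbb P[z\text{ is bad}]\le h_0\,2^{(12\varepsilon-\alpha)K}.$$

By (2.1), the sum of $h_0$ over all centers is at most $C2^{\alpha K}$. So, outside an event of probability $C2^{-\varepsilon K}$, there are at most $2^{13\varepsilon K}$ bad centers.

*Step 4: islands.* Apply Lemma 3.4, with $2Q\vee2^{L+1}$ in place of $Q$, both to $\omega$ and to its time reversal. The second application is legitimate because $\omega\mapsto(\omega_{T-t}-\omega_T)_t$ is a weight-preserving injection from $\Omega_N$ to $\Omega_{2N}$.

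Suppose that $z$ is not bad. Exclude the skipped levels, the last $L$ levels, and the levels excluded by Steps 1 and 2 or by the two applications of Lemma 3.4. At least $\varepsilon K$ levels remain. For each remaining $k$, every edge of $\partial V_k$ is a long step whose endpoint in $V_k$ lies in the set $\mathcal S$ of Lemma 3.4. Assertion 1 of that lemma bounds $\#\partial V_k$.

Suppose that $V_k$ contains neither $\omega_0$ nor $\omega_T$. For a step entering $V_k$, assertion 3 gives a segment with vertices in $V_k$ which is separated from the later path. Assertion 2 for the reversal separates it from the earlier path. It is therefore an island of size $2r'$. Steps leaving $V_k$ are handled by exchanging the two directions. Hence $V_k$ is nice for large $A$.

*Step 5: exceptional clusters.* Take $c_1=\varepsilon$. By Step 4, each vertex of an exceptional cluster is within $r_K/2$ of a bad center. A step at that vertex belongs to a trial for that center. It is either a final step, or part of a body which has $d_n\le2r_K$ and lies inside the cluster. So (3.3) gives, with sums over exceptional clusters,

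$$\sum_V(\#\partial V+2)\le CK2^{13\varepsilon K},\qquad\sum_V(\widetilde U(V)+1)\le CK2^{13\varepsilon K}\widetilde a(r_K).$$

Since $39\varepsilon<\beta/2$, this implies (3.1) for large $K$. ∎

## 4 The core argument

### 4.1 Transferring a bound to a larger scale

**Definition 4.1.** A radius $r$ is *$(\lambda,\mathsf p)$-low* if $\nu_r[\widetilde\ell\le\lambda\ell]\ge\mathsf p$.

A *configuration* is a path $\omega$ with two marked times $s,t$. We call $\omega_s$ and $\omega_t$ its *terminals* and write $R=R_{G(\omega)}(\omega_s,\omega_t)$. Let $\mathbf P_N$ be either of the following finite measures on configurations:

- the measure $\nu_N$, with $(s,t)=(0,T)$;
- the measure giving mass $N^{-2\alpha}\nu_N[\omega]$ to each triple with $0\le s,t\le T$.

In both cases, (2.2) and (2.7) give $\mathbf P_N[R]\le Ca(N)$, where $\mathbf P_N[\cdot]$ also denotes integration.

**Proposition 4.2.** *There is $\delta\in(0,1)$ such that for each $\mathsf p\in(0,1)$ there is $K_0$ with the following property. Suppose that $K\ge K_0$, that $r_K\ge K_0\rho_*$, and that every $r\in[r_K,2^{-\delta K}N]$ is $(\lambda,\mathsf p)$-low. Then*

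$$\mathbf P_N\big[\widetilde R>\lambda R+K^{-1/2}\lambda a(N)\big]\le K^{-1/4}.$$

For each configuration, fix an acyclic flow $f$ attaining $R$. Let $\mu$ be its energy measure, obtained by giving half of $w(e)|f(e)|^q$ to each endpoint of $e$. Its total mass is $R$. We will bound $\widetilde R$ by rerouting $f$ inside disjoint clusters.

**Lemma 4.3.** *For a cluster $V$, let $\Phi$ be $\sum_{e\in\partial V}|f(e)|$ plus the number of terminals in $V$. One can change $f$ on $G[V]$, keeping it a unit flow, so that its $\widetilde w$-energy measure gives $V$ mass at most $\Phi^q(\widetilde U(V)+1)$. Moreover, $\mu(V)\le\Phi^q(U(V)+1)$.*

*Proof.* The divergence of $f|_{G[V]}$ has total variation at most $\Phi$ and sums to zero on each component. It is therefore a combination of differences $\mathbf 1_x-\mathbf 1_y$, with $x$ and $y$ in the same component and nonnegative coefficients summing to at most $\Phi$. Take the same combination of optimal unit flows and apply Minkowski's inequality. The boundary edges contribute at most $\Phi^q$. The same construction for $w$, together with the optimality of $f$, proves the second assertion. ∎

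### 4.2 Proof of Proposition 4.2

Constants in this proof may depend on $\mathsf p$. Take $A$ and $c_1$ from Proposition 3.2 and set

$$\delta=c_1^2/20,\qquad K_1=\lfloor c_1K/4\rfloor,\qquad I=[c_1K_1/2,K_1]\cap\mathbb Z,\qquad m=\lceil K^{1/8}\rceil.$$

*Step 1: setup.* By (2.9), there is $A_1=A_1(\mathsf p)$ such that for each $r\in[r_K,2^{-\delta K}N]$ the set

$$\mathcal A_r=\big\{\pi\in\Omega_r:\ \widetilde a(r)/A_1\le\widetilde\ell(\pi)\le\lambda\ell(\pi),\ \ a(r)/A_1\le\ell(\pi)\le A_1a(r)\big\}$$

has $\nu_r[\mathcal A_r]\ge\mathsf p/2$. In particular, for these radii,

$$1\le\widetilde a(r)\le C\lambda a(r).\tag{4.1}$$

By (2.6), we can fix $L$ such that $r_{k+L}\le r_k/(10A)$ and $A_1a(r_{k+L})<a(r_k)/A$ for all $k\in I$.

Call a cluster *free* if it contains none of $\omega_0,\omega_T,\omega_s,\omega_t$. For a free nice $k$-cluster $V$, put $\iota(V)=\max_{e\in\partial V}|f(e)|$. Choose an edge attaining the maximum and let $J(V)$ be its island from Definition 3.1. A current of magnitude $\iota(V)$ crosses this island. Together with Lemma 4.3, this shows that

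$$\mu(V)\asymp\iota(V)^qa(r_k).\tag{4.2}$$

Call a cluster of level at most $K_1+L$ *good* if it contains no terminal, it is visited during a single time interval $J\subset[1,T-1]$, and

$$\widetilde\ell(J)+1\le(1+1/K)\lambda\ell(J).\tag{4.3}$$

Let $\mathcal V_k$ be the set of free nice $k$-clusters which are not contained in a good cluster. In Steps 2–4 we will prove that

$$\sum_{k\in I}\mathbf P_N\Big[\sum_{V\in\mathcal V_k}\mu(V)\Big]\le Cm\,a(N).\tag{4.4}$$

*Step 2: resampling an island.* For $k\in I$, call a time interval *$k$-planted* if it is an island of size $2r_{k+L}$, contains neither marked time, and carries a translate of an element of $\mathcal A_{r_{k+L}}$. Its vertex set is then a $(k+L-1)$-cluster. Call it *outermost* if it is not contained in a $j$-planted interval with $j\le k-m$. Since clusters are nested or disjoint, each vertex lies in an outermost $k$-planted interval for at most $m$ values of $k$.

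Let $V\in\mathcal V_k$, $J=J(V)$ and $\pi\in\mathcal A_{r_{k+L}}$. Replace the subpath on $J$ by the translate of $\pi$ with the same first vertex. Leave the vertices before and after $J$ unchanged, and keep the marks on the same visits. This gives a configuration with path $\omega'\in\Omega_{2N}$ and energy measure $\mu'$. By the choice of $L$, the new interval $J'$ is $k$-planted. We claim that the $\mu'$-mass of its vertices satisfies

$$\mu'(J')\ge c\,\mu(V).\tag{4.5}$$

The entry and exit edges have weight $1$ in both paths. So the weighted network outside the island is the same for $\omega$ and $\omega'$. Let $F(i)$ be the least energy of that network among unit flows which send current $i$ through the island. The current $i$ for $\omega$ minimizes $F(i)+|i|^q\ell(J)$, and the current $i'$ for $\omega'$ minimizes $F(i')+|i'|^q\ell(\pi)$. Adding the two optimality inequalities gives

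$$(|i'|^q-|i|^q)(\ell(J)-\ell(\pi))\ge0.$$

Since $\ell(\pi)<\ell(J)$, we get $|i'|\ge\iota(V)$. Thus $\mu'(J')\ge\iota(V)^q\ell(\pi)$, and (4.5) follows from (4.2).

*Step 3: the new island is outermost.* Suppose that $J'$ is contained in a $j$-planted interval $J''$ of $\omega'$ with $j\le k-m$. Let $J_0\supset J$ be the corresponding interval of $\omega$, and put $r''=2r_{j+L}$. The vertices of $J_0$ have diameter at most $r''+2r_k\le2r''$. Their distance from the rest of $\omega$ exceeds $4r''-r_k>2r''$. Hence they form a $(j+L-2)$-cluster. This cluster contains $V$ and contains no terminal.

Since $\ell(J)>\ell(\pi)$, we have $\ell(J_0)\ge\ell(J'')\ge c2^{\beta m}a(r_k)$. An acyclic unit flow sends at most unit current through $J'$. So Definition 3.1 and (4.1) give

$$\widetilde\ell(J_0)+1\le\widetilde\ell(J'')+\widetilde\ell(J)+1\le\lambda\ell(J'')+C\lambda a(r_k)\le(1+C2^{-\beta m})\lambda\ell(J_0).$$

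For large $K$, the cluster is therefore good. This contradicts $V\in\mathcal V_k$.

*Step 4: counting.* Apart from the steps inside the island, the replacement changes only the exit step. Its length changes by a bounded factor. Hence

$$W(\omega)W(\pi)\le C\,W(\omega')W(\omega|_J).\tag{4.6}$$

Fix $k$. The possible paths $\pi$ have total weight at least $cr_k^\alpha$. Given the new configuration and $J'$, the original configuration, $V$ and $\pi$ are determined by $\omega|_J$. This subpath is a translate of an element of $\Omega_{r_k}$, so its possible values have total weight at most $Cr_k^\alpha$. Multiplying (4.5) by (4.6) and summing gives

$$\mathbf P_N\Big[\sum_{V\in\mathcal V_k}\mu(V)\Big]\le C\,\mathbf P_{2N}\Big[\sum_{J'\text{ outermost, }k\text{-planted}}\mu(J')\Big].$$

The sum of the right side over $k\in I$ is at most $Cm\,\mathbf P_{2N}[R]$. This proves (4.4).

*Step 5: rerouting.* Outside a set of $\mathbf P_N$-mass $C2^{-cK}$, the estimate (3.1) holds for both $K_1$ and $K$. We work on this event. Call the following clusters *discarded*: the exceptional $K_1$-clusters, the exceptional $K$-clusters, and the nice clusters with level in $[c_1K_1/2,K]$ which are not free.

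Consider the family of all good clusters, discarded clusters, and nice clusters with level in $[c_1K/2,K]$. This family covers the vertices, so its maximal members partition them. We reroute $f$ separately in each maximal member and bound the resulting $\widetilde w$-energy.

In a good cluster, use the appropriate multiple of a flow attaining $\widetilde\ell(J)$. By (4.3), these clusters cost at most $(1+1/K)\lambda R$ in total.

In a discarded cluster, use Lemma 4.3 and $|f|\le1$. At most four maximal members are not free. By (3.1), (4.1) and (2.6), the discarded clusters cost at most $C2^{-cK}\lambda a(N)$ in total.

Every other maximal member $V$ is free and nice, with level greater than $K_1+L$. By Lemma 4.3, (4.1) and (4.2), it costs at most $C\lambda\mu(V)$. Let $\mathcal R$ be the union of these clusters. By maximality, $V$ is contained in no good or discarded cluster. In particular, its $K_1$-cluster is not exceptional. So $V$ is contained in an element of $\mathcal V_k$ for at least $c_1K_1/2$ levels $k\in I$. By (4.4), $\mu(\mathcal R)$ has integral at most $CK^{-7/8}a(N)$.

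We have shown that

$$\widetilde R\le(1+1/K)\lambda R+C\lambda\mu(\mathcal R)+C2^{-cK}\lambda a(N).$$

By Markov's inequality, the set in the proposition has mass at most $CK^{-3/8}$, which is at most $K^{-1/4}$ for large $K$. ∎

### 4.3 The two distances are nearly proportional

**Lemma 4.4.** *For $\eta,\mathsf p\in(0,1/2)$ there is an integer $H=H(\eta,\mathsf p)$ with the following property. If $r_*\ge H\rho_*$ and every $r\in[r_*,2^Hr_*]$ is $(\lambda,\mathsf p)$-low, then every $r\ge2^Hr_*$ is $((1+\eta)\lambda,1/2)$-low.*

*Proof.* Suppose that all radii in $[r_*,2^hr_*]$ are $(\lambda',\mathsf p)$-low, where $h\ge H$. Let $N\in[2^hr_*,2^{(1+\delta)h}r_*]$ and $K=\lfloor\log_2(N/r_*)\rfloor$. Then $r_K\ge r_*$ and

$$2^{-\delta K}N\le2^{(1-\delta^2)h+1}r_*\le2^hr_*.$$

Proposition 4.2 with $(s,t)=(0,T)$, together with (2.9), shows that $N$ is $((1+Ch^{-1/2})\lambda',1/2)$-low. Iterate with $h=(1+\delta)^jH$. The product of the error factors is at most $1+\eta$ for large $H$. ∎

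Let $R_N^\rho(u,v)$ be defined like $R_{q,N}(u,v)$, but with the cutoff $\rho$.

**Proposition 4.5.** *For each $\eta>0$ there is $H'$ with the following property. For all $\rho,\widetilde\rho\ge1$ there is a deterministic $\lambda>0$ such that*

$$\mathbb E\big\|R_N^{\widetilde\rho}-\lambda R_N^\rho\big\|_\infty\le\eta\,\widetilde a(N)\qquad\text{for all }N\ge H'\rho_*.$$

*Proof. Step 1: choice of $\lambda$.* Let $\eta_0\in(0,1/2)$. With $c\le1$ as in (2.4), put

$$\mathsf p_1=c/6,\qquad H_1=H(\eta_0,\mathsf p_1),\qquad\mathsf p_2=2^{-H_1}c/6,\qquad H_2=H(\eta_0,\mathsf p_2).$$

Let $s_j=2^jC(H_1\vee H_2)\rho_*$ with $C$ large. By (2.9), both $\ell$ and $\widetilde\ell$ are positive with $\nu_{s_j}$-probability at least $2/3$. Let $m_j$ be a median of $\widetilde\ell/\ell$ conditional on this event, and set

$$\lambda=\min_{0\le j\le H_2}\ \max_{j\le i\le j+H_1}m_i.$$

For a minimizing $j$, all radii in $[s_j,s_{j+H_1}]$ are $(\lambda,\mathsf p_1)$-low by (2.4). On the other hand, each interval $[j,j+H_1]$ with $0\le j\le H_2$ contains an $i$ with $m_i\ge\lambda$. By (2.4) again, all radii in $[s_{H_1},s_{H_1+H_2}]$ are $(1/\lambda,\mathsf p_2)$-low when the two cutoffs are exchanged. Applying Lemma 4.4 twice gives, for $r\ge s_{H_1+H_2}$,

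$$\nu_r\big[\widetilde\ell\le(1+\eta_0)\lambda\ell\big]\ge\tfrac12,\qquad\nu_r\big[\lambda\ell\le(1+\eta_0)\widetilde\ell\big]\ge\tfrac12.$$

In particular $\lambda a(r)\asymp\widetilde a(r)$, with constants independent of $\eta_0$.

*Step 2: most pairs of times.* Apply Proposition 4.2 in both directions, with the second choice of $\mathbf P_N$. If $N/\rho_*$ is large depending on $\eta_0$, then

$$\mathbf P_N\big[|\widetilde R-\lambda R|>C\eta_0^{1/2}\widetilde a(N)\big]\le C\eta_0^{1/2}.\tag{4.7}$$

Here we used Markov's inequality for $R/a(N)$ and $\widetilde R/\widetilde a(N)$.

*Step 3: all pairs of times.* Fix $\eta_1>0$. By (2.5) and (2.8), there is $\chi>0$ such that the following holds with $\nu_N$-probability at least $1-\eta_1$, for large $N/\rho_*$. We have $T\ge\chi N^\alpha$, and moving the marked times by at most $\chi N^\alpha$ changes $\widetilde R-\lambda R$ by at most $\eta_1\widetilde a(N)$.

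On this event, a discrepancy larger than $2\eta_1\widetilde a(N)$ at one pair forces a discrepancy larger than $\eta_1\widetilde a(N)$ at $c\chi^2N^{2\alpha}$ pairs. By (4.7), $\max_{s,t}|\widetilde R-\lambda R|/\widetilde a(N)$ therefore tends to zero in $\nu_N$-probability as $\eta_0\to0$. This is uniform over the cutoffs and the admissible $N$.

*Step 4: the stopped walk.* The path $S[0,T_N]$ equals $\omega\in\Omega_N$ with probability $W(\omega)\mathbb P[|\omega_T+S_1|>N]$. This is at most $C\kappa^{-\alpha}\nu_N[\omega]$ when $|\omega_T|\le(1-\kappa)N$. By (2.1), the remaining paths have probability at most $C\kappa^{1-\alpha}$ for $\kappa N\ge1$. So the conclusion of Step 3 also holds for $S[0,T_N]$. It holds in $L^1$ by (2.7). ∎

## 5 Convergence

### 5.1 A fixed macroscopic cutoff

Fix $\varepsilon>0$ and cut $S[0,T_N]$ into pieces at its steps of length at least $\varepsilon N$. To compare this with Definition 1.1, we need to know that pieces which come close to each other intersect.

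**Lemma 5.1.** *We have*

$$\lim_{K\to\infty}\limsup_{N\to\infty}\mathbb P\big[\text{two pieces are disjoint and at distance at most }r_K/2\big]=0.$$

*Proof.* Let $\gamma=(1-\alpha)/10$ and $r^+=2^{-\gamma K}N$. A *visit* to a center $z$ starts when the walk hits $B_{r_K}(z)$ and ends just before it next leaves $B_{r^+}(z)$. By (2.1), we may assume that the walk avoids $B_{3r^+}(\pm N)$. For large $K$, each visit which starts by time $T_N$ then lies in one piece.

*Step 1: most visits are easy to hit.* Start the walk in $B_{r_K}(z)$ and put $k_0=K$. Stage $i$ lasts until the walk leaves $B_{2r_{k_i}}(z)$. Then $k_{i+1}$ is the largest integer $k$ for which the new position lies in $B_{r_k}(z)$. Conditionally on the past, $k_i-k_{i+1}\ge j$ has probability at most $C2^{-\alpha j}$. Let $n=\lceil\gamma'K\rceil$ with $\gamma'>0$ small. An exponential moment bound gives $k_{2n}>2\gamma K$ outside an event of probability $C2^{-(\alpha-4\gamma)K}$.

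Call a stage of level $k$ *fat* if an independent walk started anywhere in $B_{r_k}(z)$ has probability at least $c_0$ of hitting its range before leaving $B_{Mr_k}(z)$. We claim that, for suitable $c_0$ and $M$, each stage is fat with conditional probability as close to $1$ as we wish.

Indeed, for small $\kappa$ the stage lasts at least $h=\lfloor\kappa r_k^\alpha\rfloor$ steps with high probability. Since $\alpha>1/2$,

$$\mathbb E\sum_{s,t<h}g(S_s-S_t)\le C\sum_{s,t<h}(1+|s-t|)^{1-1/\alpha}\le Ch^{3-1/\alpha}.$$

By the variational formula for capacity, the range of the stage has capacity at least $c'r_k^{1-\alpha}$ with high probability. The last-exit formula then bounds its hitting probability from below. By (2.1), hits after leaving $B_{Mr_k}(z)$ are negligible for large $M$. This proves the claim.

Call a visit *fat* if $k_{2n}>2\gamma K$ and at least $n$ of its first $2n$ stages are fat. By the claim and a binomial tail bound, a visit fails to be fat with conditional probability at most $C2^{-(\alpha-4\gamma)K}$.

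*Step 2: repeated visits.* By (2.1), the expected total number of visits to all centers is at most $C2^{\alpha K}$. A visit is followed by another visit to the same center with conditional probability at most $C2^{-(1-\alpha)(1-\gamma)K}$. Since $4\gamma<(1-\alpha)(1-\gamma)$, with probability tending to $1$ every visit which is followed by another is fat.

*Step 3: intersection.* Fix indices $i<j$. Stop the walk when piece $j$ first enters a ball $B_{r_K}(z)$ which was visited by piece $i$. This happens whenever the two pieces are within $r_K/2$ of each other. By Step 2, we may restrict to the event that piece $i$ contains a fat visit to $z$. This event is determined by the past.

Fix $n_0$. For large $K$, choose $n_0$ fat stages whose levels differ by at least $\sqrt K$, and try to hit them in increasing order of radius. After a failed attempt, the walk lies in the starting ball for the next attempt, except with probability $C(M2^{-\sqrt K})^\alpha$. So it hits piece $i$ before leaving $B_{r^+}(z)$ with probability at least $1-(1-c_0)^{n_0}-o_K(1)$. Such a hit belongs to piece $j$. Since $n_0$ is arbitrary and the number of pieces is tight, the lemma follows. ∎

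### 5.2 Proofs of the main results

*Proof of Theorems 1.2 and 1.3. Step 1: coupling.* The closed range of $X$ a.s. avoids $\pm1$. By the functional limit theorem, we may couple the walks along any sequence $N\to\infty$ so that $N^{-1}S_{\lfloor\,\cdot\,T_N\rfloor}\to\widehat X$ a.s.

Fix $\varepsilon$. The time intervals and the rescaled ranges of the pieces converge. Two limiting pieces with disjoint closed ranges are eventually disjoint in the walk. If their closed ranges intersect, then Lemma 5.1 shows that the discrete pieces intersect with probability tending to $1$. Distinct long steps eventually give distinct edges. Thus, after contracting the edges of weight zero, the discrete network is the one in Definition 1.1 with probability tending to $1$. A given time belongs to the same or to consecutive pieces in the two networks. Therefore

$$\mathbb P\big[R_N^{\varepsilon N}(0,1)=D^\varepsilon(0,1),\ \|R_N^{\varepsilon N}-D^\varepsilon\|_\infty\le2\big]\to1.\tag{5.1}$$

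Write $\mathfrak a^\rho(N)=\mathbb E[R_N^\rho(0,1)]$. By Lemmas 2.2 and 2.3, this is comparable to $a(N)$ when $N\ge C\rho$. By (5.1) and (2.7),

$$\mathfrak a^{\varepsilon N}(N)\to\mathfrak A(\varepsilon):=\mathbb E[D^\varepsilon(0,1)].$$

By (2.6), $c\varepsilon^{-\beta}\le\mathfrak A(\varepsilon)\le C\varepsilon^{-\alpha}$ for small $\varepsilon$.

*Step 2: convergence of the normalized distances.* Proposition 4.5 gives the following. For each $\eta>0$ there is $H$ such that for $N,N'\ge H\rho_*$,

$$\mathbb E\left\|\frac{R_N^{\widetilde\rho}}{\mathfrak a^{\widetilde\rho}(N)}-\frac{R_N^\rho}{\mathfrak a^\rho(N)}\right\|_\infty\le\eta,\qquad\left|\log\frac{\mathfrak a^{\widetilde\rho}(N)}{\mathfrak a^\rho(N)}-\log\frac{\mathfrak a^{\widetilde\rho}(N')}{\mathfrak a^\rho(N')}\right|\le\eta.\tag{5.2}$$

Take $\rho=\varepsilon N$ and $\widetilde\rho=\varepsilon'N$, and use (5.1). Since $\mathfrak A(\varepsilon)\to\infty$, the functions $D^\varepsilon/\mathfrak A(\varepsilon)$ are Cauchy in probability for the uniform norm. Let $\overline D$ be their limit, which is a function of $X$.

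Taking instead $\widetilde\rho=1$ shows that $R_N^1/\mathfrak a^1(N)\to\overline D$ uniformly in probability in our coupling. This holds for both values of $q$ in the same coupling. The limit is continuous by (2.8). It satisfies $\overline D(0,1)>0$ a.s. by Lemma 2.3, and $\mathbb E[\overline D(0,1)]=1$ by (2.7).

*Step 3: the normalizing constants.* In the second bound of (5.2), take $\widetilde\rho=\rho/x$ with $x\ge1$, $N=\rho/\varepsilon$ and $N'=\rho/\varepsilon'$. Letting $\rho\to\infty$ gives

$$\left|\log\frac{\mathfrak A(\varepsilon/x)}{\mathfrak A(\varepsilon)}-\log\frac{\mathfrak A(\varepsilon'/x)}{\mathfrak A(\varepsilon')}\right|\le\eta\qquad\text{for all }x\ge1\text{ and }\varepsilon,\varepsilon'\le1/H.$$

So $\mathfrak A(\varepsilon/x)/\mathfrak A(\varepsilon)$ has a limit as $\varepsilon\to0$. This limit is multiplicative and monotone in $x$, so it equals $x^\theta$ for some $\theta$. Letting $\varepsilon'\to0$ in the display shows that $\log(\varepsilon^\theta\mathfrak A(\varepsilon))$ is Cauchy. Hence $\varepsilon^\theta\mathfrak A(\varepsilon)$ has a positive finite limit, and $\theta\in[\beta,\alpha]$. This proves Theorem 1.2, with $D$ a constant multiple of $\overline D$.

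Finally, take $\rho=1$, $\widetilde\rho=\varepsilon N$ and $N'=xN$ in (5.2). Letting $N\to\infty$ and then $\varepsilon\to0$ gives $\mathfrak a^1(xN)/\mathfrak a^1(N)\to x^\theta$. This completes the proof of Theorem 1.3. ∎

*Proof of Corollary 1.4.* By the subadditive ergodic theorem, the number of distinct edges traversed by time $n$ is a.s. asymptotic to a constant times $n$. The constant is positive because the walk is transient. So the empirical measure of the first traversal times, divided by $T_N$, converges to Lebesgue measure on $[0,1]$. Each edge contributes one unit of degree to each of its endpoints. The correspondence given by the time parametrization, together with Theorem 1.3, now yields Gromov–Hausdorff–Prokhorov convergence.

Next we check that the metric of $\mathcal M_2$ is a resistance metric. Fix finitely many distinct points, and reduce the rescaled networks to approximating vertices. Each conductance in the reduced network is at most the reciprocal of the corresponding effective resistance. The conductances are therefore bounded. A subsequential limit of them is a finite network which realizes the limiting distances.

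By [Cro18, Theorem 1.2], rooted Gromov–Hausdorff–Prokhorov convergence of compact resistance spaces with finite measures of full support implies weak convergence of the associated processes, after isometric embedding into a common space. The process associated with the rescaled resistance and normalized degree measure on $\mathcal G_N$ is simple random walk with jump rate $2e_N\mathfrak a_2(N)$. We apply this theorem in a coupling in which the spaces converge a.s. ∎
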